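\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\y{\mathbf y}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title[A prime, a square, a cube and a sixth power]{A problem of
Hardy--Littlewood type: a prime, a square, a cube and a sixth power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that every sufficiently large integer can be written as
$p+x^2+y^3+z^6$, where $p$ is a prime and $x,y,z$ are positive integers.
\end{abstract}

\maketitle

\section{Introduction}

The representation of large integers by a prime and a few powers has been
studied since the work of Hardy and Littlewood \cite{HL}. Their conjecture on a
prime and two squares was proved by Hooley \cite{H57} in 1957 under the
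Generalised Riemann Hypothesis, and then unconditionally by Linnik \cite{Li}.
Recently, Br\"udern and Wooley \cite{BW} showed that a prime and $O(k)$
$k$-th powers suffice to represent all large integers.

We consider the equation
\begin{equation}\label{eq}
n=p+x^2+y^3+z^k
\end{equation}
in primes $p$ and positive integers $x,y,z$. Almost all positive integers have
the form $x^2+y^3+z^k$ when $k=3$, $4$ or $5$, by theorems of Davenport and
Heilbronn \cite{DH}, Roth \cite{Ro} and Vaughan \cite{V80} respectively.
Vaughan's theorem, from 1980, allows only $O(X^{1-c})$ exceptions up to $X$, for
some $c>0$. It therefore shows that \eqref{eq} is soluble for all large $n$ when
$k=5$.

When $k=6$ the reciprocals of the exponents add up to $1$. The number of
representations by $x^2+y^3+z^6$ is then bounded on average, and even square
root cancellation on the minor arcs would leave an error larger than the
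expected main term for \eqref{eq}. De la Bret\`eche and Tenenbaum \cite{BT} gave
lower bounds for the number of integers represented by sums of powers of this
kind. For the related problem of two squares, two cubes and two sixth powers,
Wooley \cite{W} obtained the asymptotic formula with at most
$O((\log X)^{3+\varepsilon})$ exceptions up to $X$. As far as we know, the
solubility of \eqref{eq} for all large $n$ has remained open for $k=6$. We
settle this case.

\begin{thm}\label{thm1}
Every sufficiently large integer $n$ can be written as $n=p+x^2+y^3+z^6$, where
$p$ is a prime and $x,y,z$ are positive integers.
\end{thm}

Our representations are of a special shape, and we do not obtain an asymptotic
formula. Theorem \ref{thm1} is deduced from the following estimate for an
exceptional set.

\begin{thm}\label{thm2}
For each $\xi>0$ there is an even positive integer $M$ with the following
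property. Suppose that $X$ is sufficiently large in terms of $\xi$, and that
$1\le n\le X^2$. Then there is an integer $c$ with $(n-c,M)=1$ such that all but
at most
\[
\xi\,\frac XM\prod_{p\mid n,\ p\nmid M}\Big(1-\frac1p\Big)
\]
of the integers $t\in(4X,5X]$ with $t\equiv c\pmod M$ and $(t,n)=1$ are of the
form $x^2+y^3+z^6$ with $x,y,z$ positive integers.
\end{thm}

We prove Theorem \ref{thm2} by estimating a variance in a residue class where
the local densities are large. The difference of two squares leads to divisors
close to $X^{1/2}$, which we compare with slightly smaller divisors. This step
uses ideas of Hooley \cite{H57,H79} and of Hall and Tenenbaum \cite{HT}. To
deduce Theorem \ref{thm1}, we show by Romanoff's method \cite{Rom} that, for a
positive proportion of these $t$, the number $n-\ell^6t$ is prime for some small
$\ell$.

We put $e(\alpha)=e^{2\pi i\alpha}$. Statements containing $\varepsilon$ are
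claimed for every fixed $\varepsilon>0$, and implicit constants may depend on
$\varepsilon$. A star on a sum restricts it to a reduced system of residues. The
functions $\tau,\varphi,\omega,\Omega$ have their usual meanings, and
\[
\Delta(m)=\sup_u\#\{k\mid m:\ u<\log k\le u+1\}
\]
is Hooley's function. Arithmetic functions of a negative integer are evaluated
at its absolute value. The number $X$ is always large, and $L=\log X$.

\section{Preparations}

Let $P_k=X^{1/k}$, and define
\[
f_k(\alpha)=\sum_{1\le x\le P_k}e(\alpha x^k),\qquad
S_k(r,b)=\sum_{x=1}^re(bx^k/r),\qquad F=f_3f_6 .
\]
For $(b,r)=1$, Theorems 4.1 and 4.2 and Lemma 4.3 of \cite{V} give
$S_k(r,b)\ll r^{1-1/k}$, $S_k(p,b)\ll p^{1/2}$ and
\begin{equation}\label{weyl}
f_3(b/r+\beta/X)\ll P_3r^{-1/3}+r^{1/2+\varepsilon}(1+|\beta|)^{1/2}.
\end{equation}
The symbol $\y$ denotes a quadruple $(y,z,y',z')$ of positive integers with
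$y,y'\le P_3$ and $z,z'\le P_6$, and we write
\[
m=m(\y)=y'^3+z'^6-y^3-z^6 .
\]
Thus $|m|\le2X$. The next three lemmata collect known results.

\begin{lemma}\label{pauc}
(i) For $k\in\{3,6\}$, the equation $x_1^k+x_2^k=x_3^k+x_4^k$ has
$O(Y^{5/3+\varepsilon})$ solutions with $1\le x_i\le Y$ and
$\{x_1,x_2\}\ne\{x_3,x_4\}$.

(ii) For any complex numbers $a_j$ one has
\[
\sum_{r\le V}\ \sums_{b\bmod r}\Big|\sum_{1\le j\le N}a_je(bj/r)\Big|^2
\ll(V^2+N)\sum_j|a_j|^2 .
\]
\end{lemma}
\begin{proof}
Part (i) is due to Hooley \cite{H80,H96}. Part (ii) is the large sieve
\cite[Chapter 7]{IK}.
\end{proof}

\begin{lemma}\label{div}
(i) One has $\sum_{d\le X}\Delta(d)/d\ll L^{1+\varepsilon}$, and
$\Delta(ab)\le\tau(a)\Delta(b)$.

(ii) If $h$ is multiplicative and $0\le h\le1$, then
\[
\sum_{d\le Y}h(d)\ll Y\exp\Big(-\sum_{p\le Y}\frac{1-h(p)}p\Big).
\]

(iii) There is an absolute constant $C$ such that every positive integer $a$ has
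a divisor $d\le a^{1/100}$ with $\tau(a)\ll\tau(d)^C$.
\end{lemma}
\begin{proof}
For (i) and (ii) see \cite[Chapters 0, 6 and 7]{HT}. For (iii) see \cite{La}.
\end{proof}

\begin{lemma}\label{fund}
Let $C\ge2$, let $s$ be sufficiently large in terms of $C$, and let $\mathcal S$
be a set of primes not exceeding $D^{1/s}$. There are numbers
$\lambda_d\in[-1,1]$, supported on squarefree $d\le D$ composed of primes in
$\mathcal S$, such that $\lambda_1=1$, $\sum_{d\mid t}\lambda_d\ge0$ for all
$t$, and
\[
\sum_d\lambda_dh(d)=\big(1+O_C(e^{-s})\big)\prod_{p\in\mathcal S}(1-h(p))
\]
for every multiplicative $h$ with $0\le h(p)\le\min(C/p,1-1/C)$.
\end{lemma}
\begin{proof}
This is the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}.
\end{proof}

We turn to the local densities. The function
\[
B(r)=\sums_{b\bmod r}r^{-4}|S_3(r,b)S_6(r,b)|^2
\]
is multiplicative, with $B(p)\ll1/p$ and $B(r)\ll1$. Hence
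\begin{equation}\label{B}
\sum_{r\ge1}B(r)r^{-2/3}<\infty .
\end{equation}
Let $g(d)$ be the proportion of quadruples modulo $d$ for which $d\mid m$. Then
$g$ is multiplicative and $dg(d)=\sum_{r\mid d}B(r)$, so that
\begin{equation}\label{g}
g(d)\ge1/d,\qquad g(p)=1/p+O(p^{-2}),\qquad g(p^j)\ll jp^{-j}.
\end{equation}
Moreover $g(p)<1$, since the congruence $m\equiv1\pmod p$ is soluble.

We give $\Z_p$ and $\widehat\Z=\prod_p\Z_p$ their Haar probability measures, and
regard periodic functions on $\Z$ as functions on $\widehat\Z$. The distribution
of $x^2+y^3+z^6$, for $(x,y,z)\in\widehat\Z^3$, has the Fourier coefficients
\[
\mathfrak s(b/r)=r^{-3}S_2(r,b)S_3(r,b)S_6(r,b),\qquad
\sums_{b\bmod r}|\mathfrak s(b/r)|^2\ll B(r)/r .
\]
By \eqref{B} it has a density $\sigma\in L^2(\widehat\Z)$. The corresponding
densities $\sigma_p$ on $\Z_p$ satisfy
\begin{equation}\label{sigp}
\int_{\Z_p}\sigma_p=1,\qquad\int_{\Z_p}(\sigma_p-1)^2\ll p^{-2},
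\end{equation}
and $\sigma=\prod_p\sigma_p$ in $L^2$. The gradient of $x^2+y^3+z^6$ vanishes
only at the origin. By the $p$-adic implicit function theorem and compactness,
we may therefore take $\sigma_p$ to be locally constant on
$\Z_p\setminus\{0\}$, and it is positive at each non-zero value of the
polynomial.

\begin{lemma}\label{local}
For every integer $n$ and prime $p$ there is $c_p\in\{1,\dots,p\}$ with
$c_p\not\equiv n\pmod p$ and $\sigma_p(c_p)>0$. When $p>64$ one may arrange that
\[
\sigma_p(c_p)\ge\begin{cases}1,&\text{if }p\equiv2\pmod3,\\
1+1/(4p),&\text{if }p\equiv1\pmod3.\end{cases}
\]
\end{lemma}
\begin{proof}
For $p\le64$ take $c_p\in\{1,2\}$. Let $p>64$ and $p\nmid c$. By Hensel's lemma,
$p^2\sigma_p(c)$ is the number of solutions of $x^2+y^3+z^6\equiv c\pmod p$. This
number is $p^2$ if $p\equiv2\pmod3$. Otherwise, by \cite[Chapter 8]{IR}, it is
\[
p^2+\sum_{\chi_2,\chi_3,\chi_6}J(\chi_2,\chi_3,\chi_6)\,\chi_2\chi_3\chi_6(c),
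\]
where $\chi_j$ runs over the non-trivial characters with $\chi_j^j$ trivial. The
Jacobi sum has modulus $p^{1/2}$ for the two triples with trivial product, and
modulus $p$ for the others. Let $u(c)$ be the contribution of these others. It
is real and has mean zero on $\mathbb F_p^\times$. A given character of order $6$
is the product of exactly one triple, so the mean of $|u|$ is at least $p$.
Hence $u(c)\ge p/2$ on some coset of the sixth powers. This coset has more than
one element, and $p/2-2p^{1/2}\ge p/4$. The lemma follows.
\end{proof}

\section{The Proof of Theorem \ref{thm2}}

Fix a smooth function $W:\mathbb R\to[0,1]$ supported on $[1,6]$ and equal to $1$
on $[2,5]$. Let $w(u)=2uW(u^2)$ for $u>0$, and $w(u)=0$ otherwise. We define
\[
A(t)=\sum_{\substack{x^2+y^3+z^6=t\\1\le y\le P_3,\ 1\le z\le P_6}}w(x/P_2),
\qquad J(u)=\int_0^1\!\!\int_0^1W(u-\eta^3-\zeta^6)\,d\eta\,d\zeta,
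\]
and put $\mathfrak J=\int J(u)^2du$. Note that $J=1$ on $[4,5]$. The function
\[
G(u,v)=w\Big(\frac{v+u}2\Big)w\Big(\frac{v-u}2\Big)
\]
is supported in $|u|\le2$, $2\le v\le5$. For a periodic function $\lambda$ and
$\rho\ge1$, let
\[
K_\rho(\y;\lambda)=\sum_{\substack{hk=m,\ k\ge1\\h\equiv k\ (\mathrm{mod}\ 2)}}
G\Big(\frac h{\rho P_2},\frac{\rho k}{P_2}\Big)
\lambda\Big(y^3+z^6+\Big(\frac{h+k}2\Big)^2\Big).
\]
On writing $h=x-x'$ and $k=x+x'$, we see that
\begin{equation}\label{open}
\sum_t\lambda(t)A(t)^2=\sum_\y K_1(\y;\lambda).
\end{equation}
We set $R=\exp(L^{1/1000})$. We shall evaluate the sum of $K_R$, and then compare
$K_1$ with $K_R$. Both steps require estimates for
\[
E(r,\beta)=\frac1r\ \sums_{b\bmod r}|F(b/r+\beta/X)|^2 .
\]
In the next lemma a prime factor is extracted before the large sieve is applied.
A device of this kind was used by Liu and Zhao \cite{LZ}; see also
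\cite[Section 2]{BW}.

\begin{lemma}\label{E}
(i) If $r\le X^{1/200}$, then $E(r,0)\ll XB(r)/r+X^{9/10}$.

(ii) If $0\le\varpi(r)\le1$, and $\varpi$ is supported on $(X^{2/5},10P_2]$, then
\[
\sum_r\varpi(r)E(r,0)\ll X\Big(\sum_r\frac{\varpi(r)}r+X^{-1/20}\Big)^{1/2}.
\]

(iii) If $(\log L)^2\le\nu\le L/10$, then
\[
\sum_{X^{1/200}<r\le P_2e^{-\nu}}E(r,\beta)\ll(1+|\beta|)XL^\varepsilon\nu^{-1/2}.
\]
\end{lemma}
\begin{proof}
Part (i) follows from
$F(b/r)=P_2r^{-2}S_3(r,b)S_6(r,b)+O(rP_3)$.

By orthogonality, $r^{-1}\sum_{b=1}^r|f_6(b/r+\beta/X)|^4$ is at most the number
of solutions of $r\mid z_1^6+z_2^6-z_3^6-z_4^6$ with $z_i\le P_6$. The last
expression vanishes $O(P_6^2)$ times, by Lemma \ref{pauc}(i), and otherwise has
$O(X^\varepsilon)$ divisors. For $\varpi$ as in (ii) we therefore have
\begin{equation}\label{six}
\sum_r\frac{\varpi(r)}{r^2}\sum_{b=1}^r|f_6(b/r+\beta/X)|^4
\ll P_6^2\Big(\sum_r\frac{\varpi(r)}r+X^{-1/20}\Big).
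\end{equation}
For a function $f$ of reduced fractions, let $\|f\|_V^4$ be the sum of
$|f(b/r)|^4$ over the reduced fractions modulo $1$ with $r\le V$. We apply this
notation to $f(b/r)=f_3(b/r+\beta/X)$. Lemma \ref{pauc}, applied to $f^2$, gives
$\|f\|_{10P_2}^4\ll XP_3^2$. Since $P_2P_3P_6=X$, part (ii) follows from
\eqref{six} and Cauchy's inequality.

We now prove (iii). For $r\le X^{2/5}$, the estimate \eqref{weyl} gives
\[
|f(b/r)|^2\ll(1+|\beta|)X^{2/3+\varepsilon}r^{-2/3}.
\]
The number of triples $r\le2V$, $z,z'\le P_6$ with $r\mid z^6-z'^6$ is
$O(VP_6+P_6^2X^\varepsilon)$. Hence a range $V<r\le2V$ within
$(X^{1/200},X^{2/5}]$ contributes
\[
\ll(1+|\beta|)X^\varepsilon(X^{5/6}V^{1/3}+XV^{-2/3})\ll(1+|\beta|)X^{1-1/400},
\]
which is acceptable.

Now put $V=P_2e^{-\nu}$. We claim that
\begin{equation}\label{claim}
\|f\|_V\ll X^{1/4}P_3^{1/2}(\nu^{-1}\log L)^{1/2}.
\end{equation}
Let $p$ run over the primes in $(L^{20},e^{\nu/2}]$. Write
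$f=f^{(0)}+\sum_pf^{(p)}$, where $f^{(0)}$ contains the terms $y$ divisible by
none of these primes, and $f^{(p)}$ contains those for which $p$ is the least
such prime factor. By Lemma \ref{div}(ii), $f^{(0)}$ has
$O(P_3\nu^{-1}\log L)$ terms, so it satisfies the bound \eqref{claim} by Lemma
\ref{pauc}. Next, we have
\[
f^{(p)}(b/r)=\sum_{u\le P_3/p}a_{p,u}\,e(bp^3u^3/r),\qquad|a_{p,u}|\le1 .
\]
If $p\nmid r$, then $bp^3$ runs with $b$ over the reduced residues. Since
$V^2\le Xp^{-3}$, Lemma \ref{pauc} yields
\[
\sum_p\|1_{p\nmid r}f^{(p)}\|_V\ll\sum_p(Xp^{-3})^{1/4}(P_3/p)^{1/2}
\ll X^{1/4}P_3^{1/2}L^{-5}.
\]
Each $r$ has at most $L$ prime factors, so H\"older's inequality and Lemma
\ref{pauc} give
\[
\Big\|\sum_p1_{p\mid r}f^{(p)}\Big\|_V^4\le L^3\sum_p\|f^{(p)}\|_V^4
\ll L^3\sum_pX(P_3/p)^2\ll XP_3^2L^{-17}.
\]
This proves \eqref{claim}. By \eqref{six}, \eqref{claim} and Cauchy's inequality,
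the moduli $r>X^{2/5}$ with $P_2e^{-2\nu}<r\le P_2e^{-\nu}$ contribute
$O(X\nu^{-1/2}\log L)$. We obtain (iii) on applying this with
$\nu,2\nu,4\nu,\dots$ in place of $\nu$.
\end{proof}

\begin{lemma}\label{main}
Let $\lambda$ be the characteristic function of a residue class modulo $q$, where
$q\le L$. Then
\[
\sum_\y K_R(\y;\lambda)=X\mathfrak J\int_{\widehat\Z}\lambda\sigma^2
+O(q^2XL^{-1/2000+\varepsilon}).
\]
\end{lemma}
\begin{proof}
Let $\Psi=\lambda(y^3+z^6+(h+k)^2/4)$ if $h\equiv k\pmod2$, and $\Psi=0$
otherwise. This has period $2q$ in each variable. Write $\E_h$ for the mean of a
periodic function of $h$. For fixed $\y$ and $k$, orthogonality modulo $2qk$
gives
\[
\sum_{h:\,hk=m}\Psi=\frac1k\sum_{\alpha\in\mathbb Q/\Z}
\E_h\big(\Psi\,e(\alpha(m-hk))\big).
\]
Here a term vanishes unless the denominator $r$ of $\alpha$ divides $2qk$. The
function $G_1(u,v)=G(u/v,v)$ is smooth and compactly supported, and
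\begin{equation}\label{KR}
\sum_\y K_R(\y;\lambda)=\sum_\alpha\sum_k\frac1k\sum_\y
G_1\Big(\frac mX,\frac{Rk}{P_2}\Big)\E_h\big(\Psi\,e(\alpha(m-hk))\big).
\end{equation}

Suppose first that $r>X^{1/100}$. We apply Fourier inversion to the first
variable of $G_1$, and detect the condition on $y^3+z^6$ by additive characters
modulo $q$. The sum over $\y$ in \eqref{KR} is then
\[
\ll\frac1q\sum_{a=1}^q\int
\frac{|F(\alpha+\beta/X)|^2+|F(\alpha+a/q+\beta/X)|^2}{(1+|\beta|)^3}\,d\beta .
\]
The sum of $1/k$ over $2\le Rk/P_2\le5$ with $r\mid2qk$ is $O(q/r)$, and it is
empty unless $r\le10qP_2/R$. The denominator of $\alpha+a/q$ lies between $r/q$
and $rq$. By Lemma \ref{E}(iii), these terms contribute
\[
\ll q^2\int\sum_{X^{1/200}<r\le P_2R^{-1/2}}\frac{E(r,\beta)}{(1+|\beta|)^3}\,
d\beta\ll q^2XL^{-1/2000+\varepsilon}.
\]

Suppose next that $r\le X^{1/100}$. We split $k,y,z,y',z'$ into classes modulo
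$2qr$, and replace sums by integrals. The term $\alpha$ of \eqref{KR} becomes
$X\mathcal I\,\mathcal M(\alpha)+O(qrX/P_6)$, where $\mathcal M(\alpha)$ is the
mean of $\Psi\,e(\alpha(m-hk))$ over all six variables, and
\[
\mathcal I=\int_{[0,1]^4}\int G_1(\eta'^3+\zeta'^6-\eta^3-\zeta^6,v)\,
\frac{dv}v\,d\eta\,d\zeta\,d\eta'd\zeta' .
\]
The errors total $O(X^{9/10})$. A change of variable shows that
\[
\int G_1(u,v)\,\frac{dv}v=2\int W(v)W(v-u)\,dv,
\]
whence $\mathcal I=2\mathfrak J$. On returning to $x=(k+h)/2$ and $x'=(k-h)/2$, we
have $m-hk=(x'^2+y'^3+z'^6)-(x^2+y^3+z^6)$, and so
\[
\mathcal M(\alpha)=\tfrac12\,\mathfrak s(\alpha)\int_{\widehat\Z}
\lambda(t)\sigma(t)e(-\alpha t)\,dt .
\]
By Parseval's identity, the sum of $2\mathcal M(\alpha)$ over all $\alpha$ is
$\int\lambda\sigma^2$. By Cauchy's inequality and \eqref{B}, the terms with
$r>X^{1/100}$ contribute $O(X^{-1/600})$ to it. This proves the lemma.
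\end{proof}

\begin{lemma}\label{sparse}
Fix $\gamma\in(0,1]$. Let $P_2/L\le V\le5P_2$, and let $\mathcal H$ be a set of
$O(VL^{-\gamma})$ integers in $(V,2V]$. Then
\[
\sum_{h\in\mathcal H}\#\{\y:\ h\mid m\}\ll XL^{-\gamma/10+\varepsilon}.
\]
\end{lemma}
\begin{proof}
By orthogonality the sum equals $\sum_r\varpi(r)E(r,0)$, where
\[
\varpi(r)=\sum_{h\in\mathcal H,\ r\mid h}\frac rh\ll\min(1,rL^{-\gamma})
\le r^{1/3}L^{-\gamma/3}.
\]
Lemma \ref{E}(i) and \eqref{B} show that the terms $r\le X^{1/200}$ contribute
$O(XL^{-\gamma/3})$. Put $\nu=L^{\gamma/5}$. The range
$X^{1/200}<r\le P_2e^{-\nu}$ is covered by Lemma \ref{E}(iii). Finally, Cauchy's
inequality gives
\begin{align*}
\sum_{r>P_2e^{-\nu}}\frac{\varpi(r)}r
&\le\frac1V\sum_{h\in\mathcal H}\ \sum_{j\mid h,\ j\le10e^\nu}1\\
&\ll L^{-\gamma/2}\Big(\sum_{j,j'\le10e^\nu}\frac1{[j,j']}\Big)^{1/2}
\ll L^{-\gamma/2}\nu^{3/2}=L^{-\gamma/5},
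\end{align*}
and Lemma \ref{E}(ii) deals with the remaining terms.
\end{proof}

Let $U=X^{1/(\log L)^2}$, and let $\mathcal D$ be the set of positive integers
with no prime factor exceeding $U$. For $m\ne0$, let $m^\flat$ be the largest
divisor of $m$ in $\mathcal D$. The following lemma is a crude estimate of the
type considered by Nair and Tenenbaum \cite{NT}.

\begin{lemma}\label{sieve}
Let $1\le T\le L$, and suppose that $0\le\Phi(d)\ll L\tau(d)^2$ for $d\le2X$.
Then
\[
\sum_{\substack{\y\\0<|m|\le2X/T}}\tau(m/m^\flat)\Phi(m^\flat)
\ll XT^{-1/3}L^{-1+\varepsilon}\sum_{d\in\mathcal D,\ d\le X}g(d)\Phi(d)+XL^{-1}.
\]
\end{lemma}
\begin{proof}
For $d\le X^{1/50}$ there are $O(g(d)X)$ quadruples with $d\mid m$. Lemma
\ref{div}(iii) and \eqref{g} therefore give, for each fixed $s$,
\[
\sum_{\y:\,m\ne0}\tau(m)^6\ll XL^{O(1)},\qquad
\sum_{\y:\,m\ne0}\tau(m/m^\flat)^s\ll_sX(\log L)^{O_s(1)}.
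\]
Thus $\tau(m/m^\flat)>L^\varepsilon$ for only $O(XL^{-C})$ quadruples, for any
fixed $C$. If $m^\flat>X^{1/100}$, then $m$ has a divisor in
$\mathcal D\cap(X^{1/100},X^{1/50}]$. The number of such quadruples is
\[
\ll X\sum_{d\in\mathcal D}g(d)(dX^{-1/100})^{1/\log U}
\ll XL^{O(1)}e^{-(\log L)^2/100}.
\]
By Cauchy's inequality, these two kinds of quadruples contribute $O(X/L)$.

For the others, we divide the range of each variable into $\lceil T\rceil$ equal
intervals. This gives boxes of volume $X_1\asymp XT^{-4}$. Once the intervals for
$z,y',z'$ are chosen, the condition $|m|\le2X/T$ confines $y$ to an interval of
length $O(P_3T^{-1/3})$. So only $O(T^{11/3})$ boxes matter. In each box, the
number of quadruples with $a\mid m$ is $g(a)X_1+O(aX/P_6)$ for $a\le X^{1/50}$.
Let $d\in\mathcal D$ with $d\le X^{1/100}$. By Lemma \ref{fund} with
$D=X^{1/100}$, the number of quadruples in the box with $m^\flat=d$ is
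\[
\ll g(d)X_1\prod_{p\le U,\ p\nmid d}(1-g(p))+X^{9/10}
\ll g(d)X_1L^{-1+\varepsilon}.
\]
The lemma follows on summing over $d$ and over the boxes.
\end{proof}

For $1\le j\le1000$, let $\mathcal P_j$ be the set of primes $p\le U$ with
\[
L^{(j-1)/1000}<\log p\le L^{j/1000},
\]
and let $\Omega_j(m)$ count the prime factors of $m$ in $\mathcal P_j$ with
multiplicity. Put $\Lambda_j=\sum_{p\in\mathcal P_j}1/p$ and
$\Lambda=(\log L)/1000$. Then $\Lambda_j\ge1$ for all $j$, and
$\Lambda_j=\Lambda+O(1)$ for $j<1000$. We call a non-zero integer $m$ \emph{rich}
if $\Omega_j(m)\ge1.7\Lambda$ for all $j<1000$, and \emph{poor} otherwise.

\begin{lemma}\label{poor}
One has
\[
\sum_{\y:\ m\ \mathrm{poor}}K_1(\y;1)\ll XL^{-10^{-6}+\varepsilon}.
\]
\end{lemma}
\begin{proof}
We have $K_1(\y;1)\ll\Delta(m)\le\tau(m/m^\flat)\Delta(m^\flat)$. On separating
the squarefull part of $d$, we find from \eqref{g} and Lemma \ref{div}(i) that
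$\sum_{d\le X}g(d)\Delta(d)\ll L^{1+\varepsilon}$. By Lemma \ref{sieve}, the
quadruples with $0<|m|\le5X/L$ therefore contribute $O(XL^{-1/3+\varepsilon})$.

In the remaining terms $m=hk$, where $|h|$ and $k$ lie in $(P_2/L,5P_2]$. As $m$
is poor, one of these two factors has $\Omega_j<0.85\Lambda$ for some $j<1000$.
By Lemma \ref{div}(ii), the number of integers $a\in(V,2V]$ with
$\Omega_j(a)<0.85\Lambda$, where $V\ge P_2/L$, is at most
\[
\sum_{a\le2V}0.85^{\,\Omega_j(a)-0.85\Lambda}
\ll Ve^{-(0.15+0.85\log0.85)\Lambda}\ll VL^{-10^{-5}}.
\]
We apply Lemma \ref{sparse} to each of the $O(\log L)$ dyadic ranges.
\end{proof}

Let $U_1=\exp(L^{1/10})$. Let $\mathcal D_1$ be the set of $d$ composed of primes
$p\le U_1$ with $\Omega(d)\ge0.17\log L$. Let $\mathcal D_2$ be the set of $d$
composed of primes in $(U_1,U]$ with $\Omega_j(d)\ge1.7\Lambda$ for
$100<j<1000$. If $m$ is rich, then $m^\flat=d_1d_2$ with $d_i\in\mathcal D_i$. The
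next proof adapts the recursion for moments in \cite[Chapter 7]{HT}.

\begin{lemma}\label{rough}
One has $\sum_{d\in\mathcal D_2}g(d)\Delta(d)\ll L^{0.803}$.
\end{lemma}
\begin{proof}
By \eqref{g}, the numbers $d$ that are not squarefree contribute $O(L^2/U_1)$,
and for the others $g(d)\ll1/d$. Fix the values $n_j=\Omega_j(d)$ for
$100<j\le1000$, and let $N=\sum n_j$. Choose independent random primes
$p_1,\dots,p_N$, the first $n_{101}$ from $\mathcal P_{101}$, the next $n_{102}$
from $\mathcal P_{102}$, and so on, where $p\in\mathcal P_j$ is drawn with
probability $1/(p\Lambda_j)$. Let $\mu_i$ be the convolution of the measures
$\frac12(\delta_0+\delta_{\log p})$ for $p=p_1,\dots,p_i$, and let
$\Theta=\sup_u\mu_N((u,u+1])$. The sum of $\Delta(d)/d$ over the squarefree $d$
with the given $n_j$ is at most
\begin{equation}\label{model}
\E(\Theta)\prod_j\frac{(2\Lambda_j)^{n_j}}{n_j!}.
\end{equation}

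Put $\psi_i(u)=\frac12\mu_i((u,u+2])$ and $M_r(i)=\int\psi_i(u)^rdu$. Then
$M_1(i)=1$, $\Theta\le2M_r(N)^{1/r}$, and
\[
2\psi_i(u)=\psi_{i-1}(u)+\psi_{i-1}(u-\log p_i).
\]
If $p_i$ is drawn from $\mathcal P_j$, write $b_i=L^{-(j-1)/1000}$. By Chebyshev's
estimate, $\log p_i$ lies in a given unit interval with probability $O(b_i)$.
Also $\psi_{i-1}(v)\le\psi_{i-1}(v'-1)+\psi_{i-1}(v'+1)$ whenever $|v-v'|\le1$.
Hence, for $1\le s\le1000$, the mean of $\psi_{i-1}(u-\log p_i)^s$ over $p_i$ is
$O(b_iM_s(i-1))$. H\"older's inequality gives $M_sM_{r-s}\le M_1M_{r-1}$ for
$1\le s<r$. By the binomial theorem we conclude that, for $2\le r\le1000$,
\[
\E M_r(i)\le2^{1-r}\,\E M_r(i-1)+Cb_i\,\E M_{r-1}(i-1),
\]
where $C$ is absolute. Define $a_0=1$ and $a_i=\frac12a_{i-1}+2^{1000}Cb_i$.
Induction on $i$ now shows that $\E M_r(i)\le a_i^{r-1}$ for $1\le r\le1000$.

Since $1.7\log2>1.17$, we have $2^{-n_j}\le L^{-1.17/1000}$ for $100<j<1000$.
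Therefore
\[
a_N\ll2^{-N}+\sum_{j=101}^{1000}2^{-(n_{j+1}+\dots+n_{1000})}L^{-(j-1)/1000}
\ll L^{-0.998}.
\]
Taking $r=1000$, we obtain $\E(\Theta)\ll a_N^{0.999}\ll L^{-0.997}$. The sum of
the products in \eqref{model} over all $(n_j)$ is at most
$\exp(2\sum_{j>100}\Lambda_j)\ll L^{1.8}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{rich}
Let $\lambda$ be the characteristic function of a residue class modulo $q$, where
$q\le L$. Then
\[
\sum_{\y:\ m\ \mathrm{rich}}|K_1(\y;\lambda)-K_R(\y;\lambda)|\ll qXL^{-1/200}.
\]
\end{lemma}
\begin{proof}
Fix $\y$ with $m$ rich, and write $m^\flat=d_1d_2$ as above. Put
\[
\Gamma_0(v)=G(me^v/X,e^{-v}),\qquad\Gamma(v)=\Gamma_0(v)-\Gamma_0(v-\log R).
\]
With $\Psi$ as in the proof of Lemma \ref{main} and $h=m/k$, we have
\[
K_1-K_R=\sum_{k\mid m}\Psi\,\Gamma(\log P_2-\log k).
\]
The function $\Gamma_0$ is supported in $[-2,0]$, and its derivatives are bounded
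uniformly in $m$. Hence
\begin{equation}\label{Gam}
\int\Gamma(v)e^{-i\theta v}dv\ll\frac{\min(1,|\theta|\log R)}{1+\theta^2}.
\end{equation}

Let $\tau_q(d)$ count the divisors of $d$ composed of primes dividing $2q$. Write
$k=k_0k_1$, where $k_0$ is such a divisor of $m$ and $(k_1,2q)=1$. There are
$\tau_q(d_1)$ choices for $k_0$. For each of them, $\Psi$ depends only on $k_1$
modulo $2q$, since $hk_1=m/k_0$. It is thus a linear combination of the
characters $\chi(k_1)$ modulo $2q$, with coefficients of modulus at most $1$.
Consequently
\[
|K_1-K_R|\le\tau_q(d_1)\sum_{\chi\bmod2q}\sup_u
\Big|\sum_{k\mid m}\chi(k)\Gamma(u-\log k)\Big|.
\]
Put $\Xi(u)=\sum_{k\mid d_1}\chi(k)\Gamma(u-\log k)$. The supremum is at most
\[
\tau(m/m^\flat)\sup_u\sum_{k\mid d_2}|\Xi(u-\log k)|
\le\tau(m/m^\flat)\Delta(d_2)\int\big(|\Xi(u)|+|\Xi'(u)|\big)du .
\]
The support of $\Xi$ lies in an interval of length $\log(9Rd_1)$. By Cauchy's
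inequality, Plancherel's theorem and \eqref{Gam}, the square of the last integral
is $O(I_\chi(d_1)\log(9Rd_1))$, where
\[
I_\chi(d)=\int\frac{\min(1,|\theta|\log R)^2}{1+\theta^2}
\Big|\sum_{k\mid d}\chi(k)k^{-i\theta}\Big|^2d\theta .
\]
For each $\chi$ we now apply Lemma \ref{sieve} with $T=1$, and then Lemma
\ref{rough}. The sum to be estimated is
\begin{equation}\label{red}
\ll qXL^{-1}+XL^{-0.197+\varepsilon}\sum_\chi\sum_{d\in\mathcal D_1}
g(d)\tau_q(d)\big(I_\chi(d)\log(9Rd)\big)^{1/2}.
\end{equation}

On extending the sum to all $d$ composed of primes $p\le U_1$, we deduce from
\eqref{g} that
\begin{align*}
\sum_{d\in\mathcal D_1}g(d)\tau_q(d)^2\Big|\sum_{k\mid d}\chi(k)k^{-i\theta}\Big|^2
&\ll L^\varepsilon\exp\Big(\sum_{p\le U_1}
\frac{2+2\,\mathrm{Re}\,\chi(p)p^{-i\theta}}p\Big)\\
&\ll L^{0.2+\varepsilon}\Big|\sum_{k\ge1}\chi(k)k^{-1-1/\log U_1-i\theta}\Big|^2 .
\end{align*}
The last series is $O(L^\varepsilon(|\theta|^{-1}+\log(2+|\theta|)))$, by the
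elementary upper bounds for Dirichlet $L$-functions. Integration over $\theta$
gives
\[
\sum_{d\in\mathcal D_1}g(d)\tau_q(d)^2I_\chi(d)\ll L^{0.2+\varepsilon}\log R
=L^{0.201+\varepsilon}.
\]
On the other hand, $\log(9Rd)\ll L^{0.1}d^{1/\log U_1}$, and so
\begin{align*}
\sum_{d\in\mathcal D_1}g(d)\log(9Rd)
&\ll L^{0.1}\sum_{d\in\mathcal D_1}g(d)\,d^{1/\log U_1}\,1.7^{\,\Omega(d)-0.17\log L}\\
&\ll L^{0.27-0.17\log1.7}\ll L^{0.18}.
\end{align*}
By Cauchy's inequality, the sum over $d$ in \eqref{red} is
$O(L^{0.1905+\varepsilon})$. Thus \eqref{red} is $O(qXL^{-0.0065+\varepsilon})$,
as required.
\end{proof}

Put $\delta=10^{-7}$. We call $\lambda$ \emph{admissible} if it is non-negative
and is a linear combination of characteristic functions of residue classes, in
which the moduli and the sum of the absolute values of the coefficients are at
most $L^\delta$.

\begin{lemma}\label{var}
Let $\lambda$ be admissible, and let $\kappa\ge0$. Then
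\[
\sum_t\lambda(t)\big(A(t)-\kappa J(t/X)\big)^2
\ll X\int_{\widehat\Z}\lambda\big((\sigma-\kappa)^2+\sigma\big)
+(1+\kappa^2)XL^{-\delta}.
\]
\end{lemma}
\begin{proof}
By splitting the variables into residue classes, we obtain
\begin{align*}
\sum_t\lambda(t)A(t)J(t/X)&=X\mathfrak J\int\lambda\sigma+O(X^{9/10}),\\
\sum_t\lambda(t)J(t/X)^2&=X\mathfrak J\int\lambda+O(X^{9/10}),
\end{align*}
and likewise $\sum_t\lambda(t)A(t)\ll X\int\lambda\sigma+X^{9/10}$.

Consider the terms $m=0$ in \eqref{open}. Those with $(y,z)=(y',z')$ contribute
at most $5\sum_t\lambda(t)A(t)$, since $w\le5$. By the divisor bound there are
$O(P_6^2X^\varepsilon)$ others, and each contributes $O(P_2L)$. As $K_R\ge0$, we
also have
\[
\sum_{\y:\,m\ne0}K_1\le\sum_\y K_R+\sum_{\y:\ m\ \mathrm{rich}}|K_1-K_R|
+\sum_{\y:\ m\ \mathrm{poor}}K_1 .
\]
Lemmata \ref{main}, \ref{poor} and \ref{rich} therefore show that
\[
\sum_t\lambda(t)A(t)^2\le X\mathfrak J\int\lambda\sigma^2
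+O\Big(X\int\lambda\sigma+XL^{-\delta}\Big).
\]
The lemma follows on expanding the square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $s$ and $Q$ be large constants, to be chosen in terms of $\xi$. Implicit
constants will not depend on them, but $X$ is large in terms of them. Put
$M=\prod_{p\le Q}p^a$, where $a\ge1$ is so large that $\sigma_p$ is constant on
$b+p^a\Z_p$ whenever $1\le b\le p\le Q$. Take $c_p$ from Lemma \ref{local}, and
choose $c\equiv c_p\pmod{p^a}$ for all $p\le Q$. Then $(n-c,M)=1$, and
\[
\kappa=\prod_{p\le Q}\sigma_p(c_p)\gg(\log Q)^{1/8}.
\]

Let $\mathcal S$ be the set of primes $p\mid n$ with $Q<p\le L^{\delta/(2s)}$,
and take $\lambda_d$ from Lemma \ref{fund} with $C=2$ and $D=L^{\delta/2}$. We
define $\lambda(t)=\sum_{d\mid t}\lambda_d$ if $t\equiv c\pmod M$, and
$\lambda(t)=0$ otherwise. This function is admissible, and on its support
$\sigma=\kappa\prod_{p>Q}\sigma_p$. For $i\in\{0,1,2\}$, it follows from
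\eqref{sigp} and Cauchy's inequality that
\[
\int_{\Z_p}\sigma_p^i=1+O(p^{-2}),\qquad
\int_{p\Z_p}\sigma_p^i=\frac1p+O(p^{-3/2}).
\]
We apply Lemma \ref{fund} with $h(p)$ equal to the second integral divided by the
first. Writing $\Pi_0=\prod_{p\in\mathcal S}(1-1/p)$, we find that
\[
\int\lambda\sigma^i=\kappa^iM^{-1}\Pi_0\big(1+O(e^{-s}+Q^{-1/2})\big)
\qquad(i=0,1,2).
\]

Let $Z$ be the number of exceptional $t$ in the theorem. For each of them we have
$A(t)=0$ and $J(t/X)=\lambda(t)=1$. Hence Lemma \ref{var} gives
\[
Z\ll XM^{-1}\Pi_0\big(e^{-s}+Q^{-1/2}+\kappa^{-1}\big)+XL^{-\delta}.
\]
Let $\Pi=\prod_{p\mid n,\,p\nmid M}(1-1/p)$. Since $n$ has $O(L)$ prime factors,
Mertens' theorem shows that $\Pi_0\ll s\Pi$ and $\Pi\gg1/\log L$. For large $X$
we conclude that
\[
Z\ll XM^{-1}\Pi\cdot s\big(e^{-s}+(\log Q)^{-1/8}\big).
\]
The theorem follows on taking first $s$ and then $Q$ sufficiently large.
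\end{proof}

\section{The Proof of Theorem \ref{thm1}}

For a large integer $n$, we put $Y=(\log n)^3$ and $X=n/(10(2Y)^6)$.

\begin{lemma}\label{primes}
There is an absolute constant $c_0>0$ with the following property. Let $M$ be
even, let $n$ be sufficiently large in terms of $M$, and let $(n-c,M)=1$. Put
$\Pi=\prod_{p\mid n,\,p\nmid M}(1-1/p)$. Then there are at least $c_0X\Pi/M$
integers $t\in(4X,5X]$, with $t\equiv c\pmod M$ and $(t,n)=1$, such that
$n-\ell^6t$ is prime for some positive integer $\ell$.
\end{lemma}
\begin{proof}
All implicit constants in this proof are absolute. Let $\ell$ and $\ell'$ run
over the primes in $(Y,2Y]$ that are congruent to $1$ modulo $M$ and do not
divide $n$. Their number $H$ satisfies $H\gg Y/(\varphi(M)\log Y)$, so that
$H\ge\log n$. Let $t$ run over the integers in $(4X,5X]$ with
$t\equiv c\pmod M$, and let $r(t)$ be the number of $\ell$ for which $n-\ell^6t$
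is prime. We have $n-\ell^6t\ge n/2>t$, so $r(t)>0$ implies $(t,n)=1$.

For fixed $\ell$, the numbers $n-\ell^6t$ run over a reduced class modulo
$M\ell^6$, in an interval of length $\ell^6X\ge n/640$. The Siegel--Walfisz
theorem gives
\begin{equation}\label{first}
\sum_tr(t)\asymp\frac{HX}{\varphi(M)\log n}.
\end{equation}

Let $\ell\ne\ell'$ and $p\nmid M$. The polynomial $(n-\ell^6t)(n-\ell'^6t)$ has
one root modulo $p$ if $p\mid n\ell\ell'(\ell^6-\ell'^6)$, and two roots
otherwise. By the upper bound sieve of Lemma \ref{fund}, the number of $t$ for
which both factors are prime is
\[
\ll\frac{XM}{\varphi(M)^2\Pi(\log n)^2}
\sum_{\substack{d\mid\ell^6-\ell'^6\\(d,M)=1}}\frac{\mu(d)^2}d .
\]
The terms $d>Y^{1/2}$ contribute $O(1)$ to the last sum, by the divisor bound.
For given $\ell'$ and squarefree $d\le Y^{1/2}$, the prime $\ell$ lies in one of
at most $6^{\omega(d)}$ classes modulo $dM$. By the Brun--Titchmarsh inequality,
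it has $O(6^{\omega(d)}H/\varphi(d))$ possible values. The sum over $d$ is
therefore bounded on average over $\ell\ne\ell'$. The terms $\ell=\ell'$ are
covered by \eqref{first}, and we obtain
\begin{equation}\label{second}
\sum_tr(t)^2\ll\frac{H^2XM}{\varphi(M)^2\Pi(\log n)^2}.
\end{equation}
The lemma follows from \eqref{first}, \eqref{second} and Cauchy's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $M$ be given by Theorem \ref{thm2} with $\xi=c_0/2$. For large $n$ we have
$n\le X^2$, and we take the class $c$ provided by that theorem. Lemma
\ref{primes} supplies more values of $t$ than there are exceptions in Theorem
\ref{thm2}. Hence there are positive integers $\ell,x,y,z$ for which
$p=n-\ell^6(x^2+y^3+z^6)$ is prime. Then
\[
n=p+(\ell^3x)^2+(\ell^2y)^3+(\ell z)^6,
\]
which is the required representation.
\end{proof}

\end{document}
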